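\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\aff}{\operatorname{aff}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\crs}{\operatorname{cr}}
\newcommand{\Pol}{\mathcal{P}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Local Balance and Geometric Overlapping:\\ Halving Hyperplanes Beyond the Selection Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $n$ points in general position in $\R^d$ have $O(n^{d-\gamma_d+\varepsilon})$ halving hyperplanes, where $\gamma_d=d/(d^2-d+1)$. In every dimension $d\geq 4$ this improves the bound $O(n^{d-1/d})$, which is what the second selection lemma gives with its optimal exponent. The result follows from a local-to-global inequality that bounds the number of facets of a $(d-1)$-dimensional complex in $\R^d$ in terms of the imbalance of the links of its ridges.
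\end{abstract}

\section{Introduction}

Geometric overlapping theorems state that when a simplicial complex is mapped to Euclidean space, some fiber meets many of its top-dimensional simplices. They are known for high dimensional expanders \cite{Gro,Opp} and, under the name of the second selection lemma, for all sufficiently dense complexes \cite{ABFK}. A main motivation for the latter is the $k$-set problem, which asks in how many ways a hyperplane can cut off $k$ of $n$ given points. Since the work of B\'ar\'any, F\"uredi and Lov\'asz \cite{BFL}, the upper bounds in general dimension have come from finding a single line that meets many halving simplices. The optimal exponent in the second selection lemma is now known \cite{Sel}, so a better bound needs a different argument. We give one, in which overlapping is found at many well separated places at once.

Fix $d\geq2$. A \emph{geometric complex} in $\R^d$ is a finite pure $(d-1)$-dimensional simplicial complex $X$ whose vertices are points of $\R^d$ in general position, i.e., any $d+1$ or fewer of them are affinely independent. Its simplices are drawn as convex hulls and may cross each other. We write $X(i)$ for the set of $i$-dimensional simplices. Elements of $X(d-1)$ are called \emph{facets} and elements of $X(d-2)$ are called \emph{ridges}. The \emph{link} $X_\tau$ of a ridge $\tau$ is the set of vertices $v$ for which $\tau\cup\{v\}$ is a facet.

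The \emph{imbalance} $b(\tau)$ of a ridge is the largest difference between the numbers of points of $X_\tau$ on the two sides of a hyperplane that contains $\tau$ and avoids $X_\tau$. We set
$$B(X)=\sum_{\tau\in X(d-2)}b(\tau),\qquad \gamma_d=\frac{d}{d^2-d+1}.$$
A ridge with small imbalance is surrounded by its facets, so $B(X)$ plays the role of the size of the boundary of $X$. Our main result is the following isoperimetric inequality.

\begin{theorem}[Isoperimetric inequality for geometric complexes]
\label{main thm}
For every $d\geq2$ and $\varepsilon>0$ there is a constant $C$ such that every geometric complex $X$ in $\R^d$ satisfies
$$|X(d-1)|\leq C\, B(X)^{\gamma_d+\varepsilon}\,|X(d-2)|^{(d-1)\gamma_d}.$$
\end{theorem}

Let $P$ be a set of $n$ points in general position in $\R^d$. A $d$-element subset of $P$ is a \emph{$k$-facet} if one of the open half-spaces bounded by its affine hull contains exactly $k$ points of $P$. For $k=\lfloor (n-d)/2\rfloor$, this affine hull is a \emph{halving hyperplane}. A \emph{$k$-set} is a $k$-element subset cut out of $P$ by an open half-space. In the complex formed by the $k$-facets, every ridge has imbalance at most $2$. This gives:

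\begin{corollary}[Halving hyperplanes and $k$-sets]
\label{k-set coro}
For every $d\geq2$ and $\varepsilon>0$, a set of $n$ points in general position in $\R^d$ has $O_{d,\varepsilon}(n^{d-\gamma_d+\varepsilon})$ halving hyperplanes. For $0\leq k\leq (n-d)/2$, the number of its $k$-sets is
$$O_{d,\varepsilon}\left(n^{\lfloor d/2\rfloor}(k+1)^{\lceil d/2\rceil-\gamma_d+\varepsilon}\right).$$
\end{corollary}

\begin{corollary}[Several levels]
\label{levels coro}
In the same setting, for every non-empty $L\subseteq\{0,\dots,n-d\}$, the total number of $k$-facets with $k\in L$ is $O_{d,\varepsilon}(|L|^{\gamma_d}n^{d-\gamma_d+\varepsilon})$.
\end{corollary}

These bounds relate to earlier work as follows:
\begin{itemize}
\item In general dimension, the first power saving over $n^d$ is due to Alon, B\'ar\'any, F\"uredi and Kleitman \cite{ABFK}, together with \v{Z}ivaljevi\'c and Vre\'cica \cite{ZV}. Rubin \cite{Rub} obtained a saving of order $d^{-5}$ in the exponent. The best previous bound is $O(n^{d-1/d})$, proved in \cite{Sel}. Since $1/\gamma_d=d-1+1/d<d$, Corollary \ref{k-set coro} improves on it by a power of $n$ for every $d\geq 4$.
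\item For $d=4$, Sharir \cite{Sha} obtained the exponent $4-1/18$, and \cite{Sel} gives $4-1/4$. We obtain $4-4/13+\varepsilon$.
\item For $d=2$ we recover, up to $\varepsilon$, Dey's improvement \cite{Dey} of Lov\'asz's exponent $3/2$ \cite{Lov} to $4/3$. Theorem \ref{main thm} extends that improvement to all dimensions. For $d=2,3$, better bounds than ours are known, see \cite{OAI,SST,Three}.
\item The problem is still far from closed: T\'oth's examples \cite{Toth} have $n^{d-1}e^{\Omega(\sqrt{\log n})}$ halving hyperplanes.
\end{itemize}

To prove Theorem \ref{main thm}, we measure the length of a path in $\R^d$ by the number of facets it meets, and we estimate the size of a net for this notion of length from both sides. Throughout, we write
$$t=|X(d-1)|,\qquad N=|X(d-2)|,\qquad R=t/N.$$
The first estimate says that $X$ behaves like an arrangement of $B(X)$ hyperplanes, however large $t$ is.

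\begin{theorem}[Covering - informal]
\label{covering intro}
For $0<M\leq 2B(X)$ there is a set of $O((B(X)/M)^{d+\varepsilon})$ points that can be reached from every generic point by a path meeting at most $M$ facets.
\end{theorem}

The second estimate uses only the average degree.

\begin{theorem}[Overlapping away from a given set - informal]
\label{overlap intro}
If $R$ is large, then for every set $Z$ of at most $t/R^d$ points outside the facets, there is a point from which every path to $Z$ meets $\Omega(R^d)$ facets.
\end{theorem}

Taking $M$ of order $R^d$, the two estimates give $t/R^d=O((B(X)/R^d)^{d+\varepsilon})$, which rearranges to Theorem \ref{main thm}.

\begin{remark}
The balance of $k$-facets around a ridge, and the resulting bound on the number of them met by a line, go back to Lov\'asz \cite{Lov}, see also \cite{BFL}. Theorem \ref{covering intro} is modeled on the packing lemma of Chazelle and Welzl \cite{CW} for hyperplanes, and its proof iterates cuttings as in \cite{Cha}. The proof of Theorem \ref{overlap intro} is a filling argument in the spirit of Gromov \cite{Gro,DKW}, arranged as in the fixed point theorem of Eilenberg and Montgomery \cite{EM}. It uses polynomial interpolation and partite stresses of the kind studied in \cite{Lee,KNN}. The existence of one point that is separated from infinity by $\Omega(R^d)$ facets is a form of the second selection lemma with the exponent of \cite{Sel}, and we claim no novelty for that special case.
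\end{remark}

\paragraph{Structure of the paper.} Section \ref{imbalance sec} collects the basic properties of the imbalance. In Section \ref{localization sec}, we show that a complex can be replaced locally by hyperplanes, with an error controlled by the imbalance. Section \ref{covering sec} contains the covering theorem. In Section \ref{stress sec}, we associate a chain complex of polynomials with a stress on a partite complex, and in Section \ref{overlap sec} we use it to prove the overlapping theorem. In Section \ref{main sec}, we deduce Theorem \ref{main thm} and its corollaries.

\section{Geometric complexes and imbalance}
\label{imbalance sec}

Let $X$ be a geometric complex in $\R^d$. When we speak of intersections, a simplex is identified with its closed convex hull. For $S\subseteq\R^d$, let $B(S)$ be the sum of $b(\tau)$ over the ridges that meet $S$. For an oriented hyperplane $H$ and a point $v\notin H$, let $\sgn_H(v)\in\{1,-1\}$ be the side of $H$ that contains $v$.

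Let $\tau$ be a ridge and let $H\supseteq\tau$ be an oriented hyperplane that avoids $X_\tau$. Denote by $H_\theta$, $0\leq\theta\leq\pi$, the rotation of $H$ about $\aff\tau$ by the angle $\theta$. Each $v\in X_\tau$ lies on $H_\theta$ for exactly one value $\theta_v\in(0,\pi)$, and changes sides there. By general position, the values $\theta_v$ are distinct.

\begin{lemma}
\label{balance lemma}
Let $\tau$ and $H$ be as above.
\begin{enumerate}
\item For every closed segment $s\subseteq\R^d$,
$$\Bigl|\sum_{v\in X_\tau:\ \aff(\tau\cup\{v\})\cap s\neq\emptyset}\sgn_H(v)\Bigr|\leq 2b(\tau).$$
\item $b(\tau)\geq1$. In particular, $B(X)\geq N$.
\item $b(\tau)$ is unchanged by a sufficiently small perturbation of the vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\theta$ different from all the $\theta_v$, put $f(\theta)=\sum_{v\in X_\tau}\sgn_{H_\theta}(v)$. Then $|f(\theta)|\leq b(\tau)$, and for $\theta'<\theta''$,
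$$f(\theta')-f(\theta'')=2\sum_{\theta'<\theta_v<\theta''}\sgn_H(v).$$
Hence the sum of $\sgn_H(v)$ over the $v$ with $\theta_v$ in any given interval has absolute value at most $b(\tau)$. An interval containing a single $\theta_v$ gives the second assertion.

For the first, project along $\aff\tau$ to a plane, sending $\aff\tau$ to the origin. The lines through the origin that meet the image of $s$ form a connected subset of the projective line. So $\{\theta\in(0,\pi):H_\theta\cap s\neq\emptyset\}$ is a union of at most two disjoint intervals.

Finally, the partitions of $X_\tau$ that occur in the definition of $b(\tau)$ are exactly those obtained from a hyperplane $\aff(\tau\cup\{v\})$, $v\in X_\tau$, by assigning $v$ to one of its sides. By general position, these partitions are stable.
\end{proof}

The next lemma is Lov\'asz's observation.

\begin{lemma}
\label{k-facet lemma}
Let $P$ be a set of $n$ points in general position, let $L\subseteq\{0,\dots,n-d\}$, and let $X$ be the complex generated by the $k$-facets of $P$ with $k\in L$. Then $b(\tau)\leq2|L|$ for every ridge $\tau$.
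\end{lemma}

\begin{proof}
Let $H\supseteq\tau$ avoid $X_\tau$. After a small rotation, it avoids all of $P\setminus\tau$, so $\theta_v$ is defined for every $v\in P\setminus\tau$. Let $g(\theta)$ be the number of points of $P$ on the open positive side of $H_\theta$. As $\theta$ passes $\theta_v$, the value of $g$ changes by $-\sgn_H(v)$. We have $v\in X_\tau$ exactly when this step is between $k$ and $k+1$ for some $k\in L\cup\{n-d-l:l\in L\}$. For each $k$, the steps from $k$ to $k+1$ alternate with those from $k+1$ to $k$. Therefore each of the at most $2|L|$ values of $k$ contributes $0$ or $\pm1$ to $\sum_{v\in X_\tau}\sgn_H(v)$.
\end{proof}

\section{Crossing numbers and localization}
\label{localization sec}

\begin{definition}
A segment $[a,b]$ with $a\neq b$ is generic if it meets no ridge and its endpoints lie in no facet. In this case $\crs([a,b])$ is the number of facets that it meets. For a closed segment $s$, we denote by $\crs_s(a,b)$ the number of facets $\sigma$ that meet $[a,b]$ and satisfy $\aff\sigma\cap s\neq\emptyset$.
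\end{definition}

The pairs $(a,b)$ that give generic segments form an open dense set. If a generic segment meets a facet, it does so transversally, at a point interior to both. Thus the set of facets met by a generic segment is stable under small perturbations of its endpoints. Note also that $\crs(s)=\crs_s(a,b)$ for $s=[a,b]$.

\begin{proposition}
\label{triangle prop}
If $[a,b]$, $[a,c]$ and $[c,b]$ are generic, then for every closed segment $s$,
$$\crs_s(a,b)\leq\crs_s(a,c)+\crs_s(c,b)+2B(\conv\{a,b,c\}).$$
\end{proposition}

\begin{proof}
Put $A=\conv\{a,b,c\}$. A small perturbation of $a,b,c$, with $s$ fixed, preserves the three crossing numbers and does not increase $B(A)$. We may therefore assume the following:
\begin{itemize}
\item $\Pi=\aff A$ is a plane, and it meets the affine hull of each ridge in exactly one point.
\item $\Pi$ misses every simplex of $X$ of dimension at most $d-3$.
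\item The vector $b-a$ is not parallel to any facet.
\end{itemize}
For a facet $\sigma$, the set $\sigma\cap\Pi$ is then either empty or a non-degenerate segment, whose endpoints are exactly the points where $\Pi$ meets ridges of $\sigma$. Since the sides of $A$ are generic, $\sigma\cap A$ is also empty or a non-degenerate segment. Each of its endpoints is either a crossing of $\sigma$ with a side of $A$, or an interior point of $A$ that lies on exactly one ridge of $\sigma$.

Let $\ell$ be the affine function on $\Pi$ with $\ell(a)=\ell(b)=0$ and $\ell(c)=1$. Consider the non-empty segments $\sigma\cap A$ for which $\aff\sigma\cap s\neq\emptyset$. The function $\ell$ is non-constant on each, and we orient each in the direction of increasing $\ell$. Exactly $\crs_s(a,b)$ of them start on $[a,b]$, and none ends there. At most $\crs_s(a,c)+\crs_s(c,b)$ of them end on the other two sides.

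Now let $\tau$ be a ridge that meets $A$, at a point $y$. The hyperplane $H=\aff\tau+\R(b-a)$ avoids $X_\tau$ and meets $\Pi$ in the line $\{\ell=\ell(y)\}$. Orient it so that its positive side contains $\{\ell>\ell(y)\}$. For $v\in X_\tau$, the segment of the facet $\tau\cup\{v\}$ starts at $y$ if $\sgn_H(v)=1$, and ends at $y$ otherwise. By Lemma \ref{balance lemma}, the number of our segments that end at $\tau$ exceeds the number that start at $\tau$ by at most $2b(\tau)$. The total numbers of starts and ends are equal, and the inequality follows.
\end{proof}

\begin{corollary}[Lov\'asz's lemma]
\label{lovasz coro}
Every generic segment $s$ satisfies $\crs(s)\leq2B(X)$.
\end{corollary}

\begin{proof}
Perturb $s$ so that its line meets no ridge. Choose a large triangle $abc$ with $s\subseteq[a,b]$ whose other two sides miss all the facets. Then $\crs(s)\leq\crs_s(a,b)\leq2B(X)$.
\end{proof}

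For an open $d$-simplex $U\subseteq\R^d$, let $\crs(U)$ be the maximum of $\crs(s)$ over the generic segments $s\subseteq U$. The number of facets that meet $U$ may be much larger than $\crs(U)$. Nevertheless, $O(\crs(U))$ hyperplanes control the crossings of all segments in $U$.

\begin{proposition}[Localization]
\label{localization prop}
For every open $d$-simplex $U$ there is a multiset $\mathcal H$ of at most $d\crs(U)$ hyperplanes such that every generic segment $s\subseteq U$ satisfies
$$\crs(s)\leq2\,|\{H\in\mathcal H:H\cap s\neq\emptyset\}|+4dB(U).$$
\end{proposition}

\begin{proof}
Let $\Delta=\conv\{a_0,\dots,a_d\}\subseteq U$ be a $d$-simplex with generic edges. Form a multiset $\mathcal H(\Delta)$ by taking $\aff\sigma$ once for every pair $(\sigma,j)$, $0\leq j<d$, such that the facet $\sigma$ meets $[a_j,a_{j+1}]$. It has at most $d\crs(U)$ members. Only finitely many multisets arise in this way. So there is a sequence of such simplices, with vertices converging to those of $U$, along which $\mathcal H(\Delta)$ is a fixed multiset $\mathcal H$.

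Let $s=[p,q]\subseteq U$ be generic, and choose $\Delta$ in the sequence that contains $s$ in its interior. Then
$$E:=\sum_{j=0}^{d-1}\crs_s(a_j,a_{j+1})=|\{H\in\mathcal H:H\cap s\neq\emptyset\}|.$$
Write $p=\sum_i\beta_ia_i$ with $\beta_i>0$ and $\sum_i\beta_i=1$, and put
$$p_j=\frac{\beta_0a_0+\dots+\beta_ja_j}{\beta_0+\dots+\beta_j}.$$
Thus $p_0=a_0$, $p_d=p$, and $p_j$ is an interior point of $[p_{j-1},a_j]$ for $j\geq1$. Define $q_j$ in the same way.

Perturb $a_0,\dots,a_d$ slightly inside $U$, moving $p$ and $q$ with them so that their barycentric coordinates are preserved. The segment $s$ in the subscript of $\crs_s$ is not moved. This changes neither $E$ nor $\crs_s(p,q)$. The linear map $(a_0,\dots,a_d)\mapsto(p_{j-1},a_j)$ is onto, so we can arrange that all the segments $[p_{j-1},a_j]$ are generic, and likewise all the segments $[q_{j-1},a_j]$. Then no $p_j$ lies in a facet, so $[p_j,a_j]\subseteq[p_{j-1},a_j]$ is generic too.

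For $1\leq j<d$, Proposition \ref{triangle prop} applied to $p_j,a_{j+1},a_j$ gives
$$\crs_s(p_j,a_{j+1})\leq\crs_s(p_{j-1},a_j)+\crs_s(a_j,a_{j+1})+2B(U).$$
Summing over $j$, we obtain
$$\crs_s(p,a_d)\leq\crs_s(p_{d-1},a_d)\leq E+2(d-1)B(U).$$
The same holds for $q$. One more application of Proposition \ref{triangle prop}, to $p,q,a_d$, gives $\crs(s)=\crs_s(p,q)\leq2E+(4d-2)B(U)$.
\end{proof}

\section{Covering}
\label{covering sec}

We use the cutting lemma of Chazelle and Friedman \cite{CF}, in its weighted form \cite{MatCut}. The version below is obtained by intersecting the cells of a cutting of $\R^d$ with $U$ and triangulating the pieces, each of which has a bounded number of faces.

\begin{theorem}[Cutting lemma]
There is a constant $C_0=C_0(d)$ with the following property. For every open $d$-simplex $U$, every finite multiset $\mathcal H$ of hyperplanes and every $r\geq1$, there are at most $C_0r^d$ open $d$-simplices in $U$ whose closures cover $\overline U$, and each of which meets at most $|\mathcal H|/r$ members of $\mathcal H$.
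\end{theorem}

The following is the precise form of Theorem \ref{covering intro}.

\begin{theorem}[Covering Theorem]
\label{covering thm}
For every $\varepsilon>0$ there is a constant $C_1=C_1(d,\varepsilon)$ with the following property. Let $X$ be a geometric complex, let $U_0$ be an open $d$-simplex and let $0<M\leq2B(X)$. Then there are at most $C_1(B(X)/M)^{d+\varepsilon}$ open $d$-simplices $U\subseteq U_0$ whose closures cover $\overline{U_0}$, and each of which satisfies $\crs(U)\leq M$.
\end{theorem}

\begin{proof}
Fix an integer $r>7d$ so large that $C_0r^d\leq(r/(7d))^{d+\varepsilon}$. For each ridge $\tau$, choose a hyperplane containing it and take it with multiplicity $b(\tau)$. This defines a multiset $\mathcal G$ of size $B(X)$. Let $h(U)$ be the number of members of $\mathcal G$ that meet $U$, so that $B(U)\leq h(U)$. Define
$$\mu(U)=\crs(U)+r\,h(U).$$

Given an open $d$-simplex $U$, take the multiset $\mathcal H$ of Proposition \ref{localization prop} and add $r$ copies of every member of $\mathcal G$ that meets $U$. The resulting multiset has at most $d\mu(U)$ members. Apply the cutting lemma to it with parameter $r$. Each new simplex $U'\subseteq U$ satisfies $r\,h(U')\leq d\mu(U)/r$. By Proposition \ref{localization prop}, it also satisfies
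$$\crs(U')\leq\frac{2d\mu(U)}{r}+4d\,h(U)\leq\frac{6d\mu(U)}{r}.$$
Therefore $\mu(U')\leq(7d/r)\mu(U)$.

By Corollary \ref{lovasz coro}, $\mu(U_0)\leq(r+2)B(X)$. Let $j\geq1$ be the least integer with $(7d/r)^j(r+2)B(X)\leq M$, and repeat the subdivision $j$ times, starting from $U_0$. All the resulting simplices have $\crs(U)\leq M$. By the minimality of $j$, their number is at most
$$(C_0r^d)^j\leq\left(\frac r{7d}\right)^{j(d+\varepsilon)}\leq\left(\frac{r(r+2)}{7d}\cdot\frac{B(X)}{M}\right)^{d+\varepsilon}.\qedhere$$
\end{proof}

\section{Stresses on partite complexes}
\label{stress sec}

In this section $X$ is $d$-partite: its vertices are divided into sides $S_1,\dots,S_d$, and every facet has one vertex in each side. The \emph{type} of a simplex is the set $I\subseteq[d]=\{1,\dots,d\}$ of the sides that it meets. Simplices are oriented by the order of the sides. All chain complexes have real coefficients and are augmented by $\R$ in degree $-1$.

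Assign distinct real numbers $\xi_v$ to the vertices. A simplex $\tau$ of type $I$ then defines a point $\xi_\tau\in\R^I$. Let $\Pol_m(I)$ be the space of real polynomials in the variables $x_i$, $i\in I$, of degree at most $m$ in each variable. We write $\Pol_m=\Pol_m([d])$, so that $\dim\Pol_m=(m+1)^d$.

\begin{definition}
Let $D\geq1$ be an integer. A function $\omega:X(d-1)\to\R$ is a $D$-stress if
$$\sum_{v\in X_\tau}\omega(\tau\cup\{v\})\,\xi_v^{\,j}=0\qquad\text{for every ridge $\tau$ and every $0\leq j<D$.}$$
\end{definition}

The $D$-stresses form a vector space of dimension at least $t-DN$. For a $D$-stress $\omega$ and $q\in\Pol_{D-1}$, the chain
$$z(\omega,q)=\sum_{\sigma\in X(d-1)}\omega(\sigma)q(\xi_\sigma)\,\sigma$$
is a cycle. Indeed, on the facets $\tau\cup\{v\}$ that contain a fixed ridge, $q(\xi_\sigma)$ is a polynomial in $\xi_v$ of degree less than $D$.

\subsection{The weight function of a stress}

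Let $\omega\neq0$ be a $D$-stress. The rational functions $e\mapsto\prod_i((\xi_\sigma)_i-e_i)^{-1}$ on $\R^d$, indexed by the facets $\sigma$, are linearly independent, since they are distinct tensor products of linearly independent functions of one variable. Hence, for every $e\in\R^d$ outside the zero set of some non-zero polynomial, there is $\lambda\neq0$ such that the numbers
$$w(\sigma)=\frac{\lambda\,\omega(\sigma)}{\prod_{i=1}^d((\xi_\sigma)_i-e_i)}$$
are defined and have sum $1$. We call such a point $e$ \emph{admissible}, and fix one for the rest of the section.

For any simplex $\tau$, let $w(\tau)$ be the sum of $w(\sigma)$ over the facets $\sigma\supseteq\tau$. In particular, $w(\emptyset)=1$. For a polynomial $g$ and $I\subseteq[d]$, let $g_I$ be obtained from $g$ by substituting $x_i=e_i$ for all $i\notin I$.

\begin{lemma}
\label{weight lemma}
For every simplex $\tau$ of type $I$ and every $g\in\Pol_D$,
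$$\sum_{\sigma\in X(d-1),\ \sigma\supseteq\tau}w(\sigma)g(\xi_\sigma)=w(\tau)g_I(\xi_\tau).$$
\end{lemma}

\begin{proof}
It suffices to show that for $i\notin I$, the substitution $x_i=e_i$ does not change the left-hand side. Write $g-g|_{x_i=e_i}=(x_i-e_i)g'$, where $g'$ has degree less than $D$ in $x_i$. Group the facets $\sigma\supseteq\tau$ according to the ridge $\sigma\setminus S_i$. Each group consists of all the facets containing that ridge, and on it $w(\sigma)((\xi_\sigma)_i-e_i)$ is a constant multiple of $\omega(\sigma)$. By the definition of a $D$-stress, the contribution of $(x_i-e_i)g'$ to each group is zero.
\end{proof}

\subsection{A chain complex of polynomials}

For $-1\leq k\leq d-1$, let
$$K_k=\bigoplus_{I\subseteq[d],\ |I|=k+1}\Pol_D(I).$$
For $I=\{i_0<\dots<i_k\}$ and $g\in\Pol_D(I)$, define $\partial g=\sum_{l=0}^k(-1)^lg_{I\setminus\{i_l\}}$, where each term lies in the summand indexed by $I\setminus\{i_l\}$. Let $K_d$ be a copy of the space of cycles in $K_{d-1}$, with $\partial:K_d\to K_{d-1}$ the inclusion. This defines a chain complex $K$.

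Let $0\leq a\leq D$ and let $Q\in\Pol_a$ satisfy $Q(e)\neq0$. Denote by $K(Q,a)$ the subcomplex of $K$ that has the summands $Q_I\Pol_{D-a}(I)$ in degrees at most $d-1$, and the copy of all its $(d-1)$-cycles in degree $d$. Its term in degree $-1$ is $\R$. If also $Q'\in\Pol_{a'}$, $Q'(e)\neq0$ and $a+a'\leq D$, then
\begin{equation}
\label{nested eq}
K(QQ',a+a')\subseteq K(Q,a).
\end{equation}

\begin{lemma}
\label{exact lemma}
The complex $K(Q,a)$ is exact.
\end{lemma}

\begin{proof}
Exactness in degrees $d$ and $d-1$ holds by definition. Each $Q_I$ is non-zero, since $Q(e)\neq0$. So, in degrees at most $d-1$, multiplication by the polynomials $Q_I$ identifies $K(Q,a)$, up to a shift of degree, with the tensor product of the $d$ two-term complexes $\Pol_{D-a}(\{i\})\to\R$ given by evaluation at $e_i$. These maps are onto. By the K\"unneth formula, the tensor product has homology only in its top degree, which corresponds to degree $d-1$.
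\end{proof}

\begin{lemma}
\label{chain map lemma}
The formula
$$\Psi(g)=\sum_{\tau\text{ of type }I}w(\tau)g(\xi_\tau)\,\tau,\qquad g\in\Pol_D(I),$$
defines a chain map from the part of $K$ of degree at most $d-1$ to $C_*(X)$, which is the identity in degree $-1$. It sends every $(d-1)$-cycle to a cycle of the form $z(\omega,q)$ with $q\in\Pol_{D-1}$.
\end{lemma}

\begin{proof}
Let $i\in I$ and let $\tau'$ have type $I\setminus\{i\}$. By Lemma \ref{weight lemma},
$$\sum_{\tau\supseteq\tau'\text{ of type }I}w(\tau)g(\xi_\tau)=\sum_{\sigma\in X(d-1),\ \sigma\supseteq\tau'}w(\sigma)g(\xi_\sigma)=w(\tau')g_{I\setminus\{i\}}(\xi_{\tau'}).$$
This says that $\partial\Psi=\Psi\partial$. In degree $-1$, the map is multiplication by $w(\emptyset)=1$.

A cycle $g\in K_{d-1}=\Pol_D$ vanishes on each hyperplane $x_i=e_i$. Hence $g=q\prod_i(x_i-e_i)$ with $q\in\Pol_{D-1}$, and $\Psi(g)=z(\omega,\lambda q)$.
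\end{proof}

\section{Geometric overlapping}
\label{overlap sec}

In this section, $\Delta\subseteq\R^d$ is a closed $d$-simplex that contains $X$ in its interior, and $Z\subseteq\Delta$ is a finite, possibly empty, set of points that lie in no facet.

Recall that a $(d-1)$-cycle in $\R^d$ has a \emph{winding number} around each point $y$ outside its support, namely its class in $H_{d-1}(\R^d\setminus\{y\};\R)\cong\R$. It is linear in the cycle and locally constant in $y$. For cycles of $X$, it vanishes on $\partial\Delta$.

We start with the partite case, using the notation of Section \ref{stress sec}.

\begin{theorem}[Overlapping Theorem - partite complexes]
\label{partite overlap thm}
Let $X$ be a $d$-partite geometric complex. Let $D\geq1$ be an integer with $t>DN+|Z|D^d$, and put $m=\lfloor D/(d+1)\rfloor$. Then there is a point $p\in\Delta$ with the following property. For every path from $p$ to $Z\cup\partial\Delta$, no non-zero $Q\in\Pol_m$ vanishes at $\xi_\sigma$ for all the facets $\sigma$ that meet the path.
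\end{theorem}

\begin{proof}
We require of a $D$-stress $\omega$ that $z(\omega,q)$ have winding number zero around every point of $Z$, for every $q\in\Pol_{D-1}$. This amounts to $|Z|D^d$ linear conditions, so some $\omega\neq0$ satisfies it. Fix such an $\omega$.

Suppose that the conclusion fails. For every $p\in\Delta$, choose a path $\pi_p$ from $p$ to $Z\cup\partial\Delta$ and a non-zero $Q_p\in\Pol_m$ that vanishes at $\xi_\sigma$ for all the facets meeting $\pi_p$. Let $O_p$ be an open ball around $p$ that meets only facets containing $p$. Then
\begin{equation}
\label{vanishing eq}
Q_p(\xi_\sigma)=0\quad\text{for every facet $\sigma$ that meets $O_p\cup\pi_p$.}
\end{equation}

Since $\Delta$ has covering dimension $d$, it has a finite cover by relatively open sets $V_j\subseteq O_{p_j}$ such that no point lies in more than $d+1$ of them. Choose a triangulation $T$ of $\Delta$ in which every simplex of $X$ is a union of simplices of $T$. Subdivide it until every closed simplex of $T$ lies in some $V_j$. Choose an admissible point $e$ with $Q_{p_j}(e)\neq0$ for all $j$, and form $K$ and $\Psi$.

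We construct chain maps $\Phi:K\to C_*(T)$ and $\Theta:C_*(T)\to K$, both equal to the identity in degree $-1$. In degrees at most $d-1$, let $\Phi$ be $\Psi$ followed by subdivision. For $g\in K_d$, let $\Phi(g)$ be the $d$-chain with boundary $\Phi(\partial g)$, which exists and is unique because $T$ triangulates a $d$-ball. The coefficient of a $d$-simplex in $\Phi(g)$ is, up to sign, the winding number of $\Psi(\partial g)$ around its interior points.

For a non-empty simplex $\eta$ of $T$, put
$$J(\eta)=\{j:\eta\subseteq V_j\},\qquad Q_\eta=\prod_{j\in J(\eta)}Q_{p_j},\qquad K^\eta=K(Q_\eta,m|J(\eta)|).$$
Here $1\leq|J(\eta)|\leq d+1$, so $m|J(\eta)|\leq D$. If $\eta'\subseteq\eta$, then $J(\eta')\supseteq J(\eta)$, and \eqref{nested eq} gives $K^{\eta'}\subseteq K^\eta$. We define $\Theta(\eta)\in K^\eta$ by induction on the dimension. The chain $\Theta(\partial\eta)$ is a cycle of $K^\eta$, so by Lemma \ref{exact lemma} it is the boundary of an element of $K^\eta$, which we take to be $\Theta(\eta)$.

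We claim that the coefficient of $\eta$ in $\Phi\Theta(\eta)$ is zero. Fix $j\in J(\eta)$ and write $p=p_j$. Thus $\eta\subseteq O_p$, and $Q_p$ divides $Q_\eta$.

Assume first that $\dim\eta\leq d-1$, and write $\Theta(\eta)=\sum_I(Q_\eta)_I\,g^I$. Only simplices $\tau$ of $X$ whose convex hull contains $\eta$ can contribute to the coefficient of $\eta$. Let $\tau$ be such a simplex, of type $I$ and of the same dimension as $\eta$. By Lemma \ref{weight lemma}, its coefficient in $\Psi\Theta(\eta)$ is
$$w(\tau)(Q_\eta)_I(\xi_\tau)\,g^I(\xi_\tau)=g^I(\xi_\tau)\sum_{\sigma\in X(d-1),\ \sigma\supseteq\tau}w(\sigma)Q_\eta(\xi_\sigma).$$
Every facet in this sum meets $O_p$, so the sum is zero by \eqref{vanishing eq}.

Assume next that $\dim\eta=d$. Then $g=\partial\Theta(\eta)\in\Pol_D$ is a cycle divisible by $Q_p$. By \eqref{vanishing eq}, the support of $\Psi(g)$ is disjoint from the connected set $O_p\cup\pi_p$, so the winding number of $\Psi(g)$ is constant on this set. At the endpoint of $\pi_p$ in $Z\cup\partial\Delta$ it is zero, by Lemma \ref{chain map lemma} and the choice of $\omega$. Hence it is zero on $\eta$, and the claim is proved.

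Thus $\Phi\Theta$ has trace $1$ in degree $-1$ and trace $0$ in every other degree. But the augmented complex $C_*(T)$ is exact, so by the Hopf trace formula the alternating sum of these traces is zero. This is a contradiction.
\end{proof}

We now deduce the precise form of Theorem \ref{overlap intro}. It includes a set $W$ of vertices, which will let us discard the facets that pass through the point $p$ itself.

\begin{theorem}[Overlapping Theorem - general complexes]
\label{overlap thm}
Let $\kappa=d!/d^d$ and $c=\kappa/(8(d+1))$. Let $X$ be a geometric complex with $R\geq1/c$, and assume that $|Z|\leq t/R^d$. Then there is a point $p\in\Delta$ with the following property. For every set $W$ of at most $cR$ vertices, every path from $p$ to $Z\cup\partial\Delta$ meets at least $(cR)^d$ facets that have no vertex in $W$.
\end{theorem}

\begin{proof}
Under a uniformly random coloring of the vertices with $d$ colors, a given facet receives all the colors with probability $\kappa$. So $X$ has a pure $d$-partite subcomplex $X'$ with at least $\kappa t$ facets and at most $N$ ridges. For $D=\lfloor\kappa R/2\rfloor$ we have
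$$DN+|Z|D^d\leq\frac{\kappa t}{2}+\left(\frac\kappa2\right)^dt<\kappa t.$$
Let $p$ be the point given by Theorem \ref{partite overlap thm} for $X'$. Here $m=\lfloor4cR\rfloor\geq2cR$.

Suppose that a path from $p$ to $Z\cup\partial\Delta$ meets fewer than $(cR)^d$ facets of $X'$ with no vertex in $W$. Since $\dim\Pol_{m-|W|}>(cR)^d$, some non-zero polynomial in $\Pol_{m-|W|}$ vanishes at $\xi_\sigma$ for all these facets. Multiply it by $\prod_{i=1}^d\prod_{v\in W\cap S_i}(x_i-\xi_v)$. The product is a non-zero element of $\Pol_m$ that vanishes at $\xi_\sigma$ for every facet of $X'$ meeting the path. This contradicts the choice of $p$.
\end{proof}

\section{The isoperimetric inequality and halving hyperplanes}
\label{main sec}

\begin{proof}[Proof of Theorem \ref{main thm}]
Write $B=B(X)$, and let $c$ be the constant of Theorem \ref{overlap thm}. If $cR<d^2$, then $t=O_d(N)$, and the inequality holds because $B\geq N$ and $d\gamma_d\geq1$. So we assume that $cR\geq d^2$, and put $M=(cR)^d/2\geq1$.

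By Lemma \ref{balance lemma}, we may perturb the vertices without changing $B$. The hyperplanes of vertex-disjoint facets can be moved independently, so we can arrange that no $d+1$ pairwise vertex-disjoint facets have a common point. For $p\in\R^d$, let $W_p$ be the set of vertices of a maximal family of pairwise vertex-disjoint facets containing $p$. Then $|W_p|\leq d^2\leq cR$, and every facet containing $p$ has a vertex in $W_p$.

We use the following observation. Let $U$ be an open $d$-simplex, let $p\in\overline U$, and let $y$ be a point that lies in no facet. The points $p'$ for which $[p',y]$ is not generic lie in finitely many hyperplanes. So there is $p'\in U$ such that $[p',y]$ is generic and $[p,p']$ meets only facets containing $p$. The path $[p,p']\cup[p',y]$ then meets at most $\crs([p',y])$ facets with no vertex in $W_p$.

Let $U_0$ be an open $d$-simplex containing $X$, and let $\Delta=\overline{U_0}$. Apply the observation with $U=U_0$ and $y\in\partial\Delta$. By Corollary \ref{lovasz coro}, every $p\in\Delta$ is joined to $\partial\Delta$ by a path that meets at most $2B$ facets with no vertex in $W_p$. Theorem \ref{overlap thm} with $Z=\emptyset$ now shows that $M\leq2B$.

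We may therefore apply Theorem \ref{covering thm}. In each of the simplices that it provides, choose a point lying in no facet, and let $Z$ be the set of these points. By the observation, every $p\in\Delta$ is joined to $Z$ by a path that meets at most $M<(cR)^d$ facets with no vertex in $W_p$. By Theorem \ref{overlap thm}, this forces $|Z|>t/R^d$. Since $M\geq 1$, we obtain
$$\frac t{R^d}<|Z|\leq C_1\left(\frac BM\right)^{d+\varepsilon}\leq C_2\,\frac{B^{d+\varepsilon}}{R^{d^2}},$$
where $C_2$ depends only on $d$ and $\varepsilon$. Substituting $R=t/N$ gives
$$t^{\,d^2-d+1}\leq C_2\,B^{d+\varepsilon}N^{d^2-d},$$
and the theorem follows by taking the root of order $d^2-d+1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{levels coro}]
Let $X$ be the complex generated by the $k$-facets with $k\in L$. Then $N\leq n^{d-1}$, and Lemma \ref{k-facet lemma} gives $B(X)\leq2|L|n^{d-1}\leq2n^d$. By Theorem \ref{main thm}, applied with $\varepsilon/d$,
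$$t=O_{d,\varepsilon}\left(|L|^{\gamma_d}\,n^{d(d-1)\gamma_d+\varepsilon}\right).$$
Finally, $d(d-1)\gamma_d=d-\gamma_d$.
\end{proof}

To pass to $k$-sets, we use the following reduction of Agarwal, Aronov, Chan and Sharir \cite{AACS}, see also \cite[Theorem 11.1.1]{MatBook} and \cite[Section 1.1]{Rub}.

\begin{theorem}
\label{reduction thm}
Let $0<\alpha<1$. Suppose that $n$ points in general position in $\R^d$ always have $O(n^{d-\alpha})$ halving hyperplanes. Then, for $0\leq k\leq(n-d)/2$, they always have $O(n^{\lfloor d/2\rfloor}(k+1)^{\lceil d/2\rceil-\alpha})$ $k$-sets.
\end{theorem}

\begin{proof}[Proof of Corollary \ref{k-set coro}]
The bound on halving hyperplanes is Corollary \ref{levels coro} with $L=\{\lfloor(n-d)/2\rfloor\}$. For $k$-sets, we may assume that $\varepsilon<\gamma_d$ and apply Theorem \ref{reduction thm} with $\alpha=\gamma_d-\varepsilon$.
\end{proof}

\begin{remark}
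Up to the factor $B(X)^\varepsilon$, Theorem \ref{main thm} is sharp for the complete $(d-1)$-dimensional complex on $n$ points, where $t$ has order $n^d$, $N$ has order $n^{d-1}$ and $B(X)\leq dt$. We do not know whether it is sharp for $d\geq3$ when the imbalances are bounded, which is the case relevant to $k$-sets.
\end{remark}

\end{document}
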